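\documentclass{amsart}
\usepackage{amssymb}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{ques}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}_\QQ}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cont}{cont}

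\title{The Hasse Principle for Random Enriques Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study rational points in Horikawa's family of Enriques surfaces, which dominates the moduli space. Ordering its members over $\QQ$ by a weighted height, we prove that a positive proportion have points everywhere locally, whereas $100\%$ have no point over any number field of odd degree. Thus almost every locally soluble member violates the Hasse principle.

The same holds for related families of Calabi--Yau varieties in every odd dimension at least $3$, and of varieties with ample canonical bundle in every dimension at least $2$. The proof bounds, on average, a descent set cut out by genus conditions on several conics at once. All results are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $q_1(x_1)$ and $q_2(x_2)$ be integral binary quadratic forms in disjoint pairs of variables $x_i=(u_i,v_i)$. Let $F(x_1,x_2)$ and $G(x_1,x_2)$ be integral forms of bidegrees $(2,2)$ and $(1,1)$. For a general choice of these, the equations
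\begin{equation}\label{eq:K3}
Y:\quad z_1^2=q_1(x_1),\qquad z_2^2=q_2(x_2),\qquad w^2=F+z_1z_2G
\end{equation}
define a K3 surface, a double cover of a product of two conics. Changing the signs of $z_1$, $z_2$ and $w$ gives an involution without fixed points, and the quotient $X$ is an Enriques surface. Horikawa showed that the general complex Enriques surface has this form \cite{Hor} (see also \cite[VIII.18]{BHPV}).

\subsection{Enriques Surfaces}
Enriques surfaces can violate the Hasse principle, and our subject is the frequency with which they do.

\begin{ques}\label{ques:main}
Among the surfaces $X$ with points over every completion of $\QQ$, what proportion have a rational point?
\end{ques}

A rational point of $X$ lifts to a quadratic twist of $Y$, and so produces points on both conics $z_i^2=dq_i(x_i)$ for a single squarefree $d$. We will see that $d$ has to divide the resultant $R$ of $q_1$, $q_2$ and $F$. These requirements can be incompatible.

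\begin{example}
Take the forms
\[q_1=u_1^2+u_1v_1-5v_1^2,\qquad q_2=-u_2^2-u_2v_2+52v_2^2,\]
of discriminants $21$ and $209$, and any $F\equiv v_1^2v_2^2$ modulo $(q_1,q_2)$. Then $R=1$, so $d=\pm1$. For $d=-1$ the first conic has no $\QQ_3$-point, and for $d=1$ the second has no $\QQ_{11}$-point. Hence none of the resulting Enriques surfaces has a rational point.
\end{example}

For typical coefficients $R$ is large, and many twists have to be excluded. We show that this can nevertheless almost always be done. Define the height of $t=(q_1,q_2,F,G)$ to be
\[\max\{|q_1|,|q_2|,|G|,|F|^{1/2}\},\]
where $|\cdot|$ denotes the largest absolute value of a coefficient. These are the weights for which \eqref{eq:K3} is homogeneous under a common rescaling of $x_1$ and $x_2$. Let $\cF(H)$ be the set of $t$ of height at most $H$ for which the conics and the branch curve are smooth and $R\neq0$.

\begin{theorem}[Theorem \ref{thm:main}, with $n=k=2$]\label{thm:INTRO enriques}
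Let $\delta=1-\frac{1+\log\log2}{\log2}=0.086\ldots$. For every $\varepsilon>0$,
\[\frac{\#\{t\in\cF(H):X_t\textnormal{ has a closed point of odd degree}\}}{\#\cF(H)}\ll_\varepsilon(\log H)^{-\delta+\varepsilon}.\]
On the other hand,
\[\liminf_{H\to\infty}\frac{\#\{t\in\cF(H):X_t(\Ad)\neq\emptyset\}}{\#\cF(H)}>0.\]
\end{theorem}

The answer to Question \ref{ques:main} is therefore zero.

\begin{corollary}[Corollary \ref{cor:main}]\label{cor:INTRO}
Ordered by height, $100\%$ of the everywhere locally soluble surfaces $X_t$ violate the Hasse principle, both for rational points and for zero-cycles of degree $1$. For $100\%$ of them, there is an algebraic Brauer--Manin obstruction to the existence of a rational point.
\end{corollary}

\begin{rem}
Enriques surfaces violating the Hasse principle were first constructed by V\'arilly-Alvarado--Viray \cite{VAV}. Balestrieri--Berg--Manes--Park--Viray \cite{BBMPV} showed that the Brauer--Manin obstruction does not explain all such failures. To our knowledge, no family dominating the moduli space was previously known to contain even a positive proportion of counterexamples.
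\end{rem}

\subsection{Other Dimensions and Degrees}
The construction makes sense with any number $n\geq2$ of conics, and with $F$ of any even degree $k\geq2$ in each $x_i$ (Definition \ref{def:family}). It gives smooth projective $n$-folds $X_t$ with trivial Albanese variety. They are Calabi--Yau when $k=2$ and $n$ is odd, and have ample canonical bundle when $k\geq4$.

\subsubsection{Theorems}
The saving improves with the dimension.

\begin{theorem}[Theorem \ref{thm:main} and Corollary \ref{cor:main}]\label{thm:INTRO general}
Theorem \ref{thm:INTRO enriques} and Corollary \ref{cor:INTRO} hold for every $n\geq2$ and every even $k\geq2$. For $n\geq3$ one may replace $\delta$ by $\frac n2-1$.
\end{theorem}

For Fano hypersurfaces the opposite is true: the Hasse principle holds for almost all of them. This was conjectured by Poonen--Voloch \cite{PV} and proved by Browning--Le Boudec--Sawin \cite{BLS}, with the case of cubic surfaces due to Browning--Zanoli \cite{BZ}. Bright \cite{Bri} gives conditions under which almost no member of a family has a Brauer--Manin obstruction. One of them is that the geometric Picard group is torsion-free, which fails here.

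The closest earlier results concern curves. Bhargava \cite{Bha} showed that the proportion of hyperelliptic curves without rational points tends to $1$ with the genus. Bhargava--Gross--Wang \cite{BGW} showed that, in each genus, a positive proportion of the locally soluble ones have no point of odd degree.

\subsubsection{Heuristic}
The following count motivates the proof, but is not part of it. A typical $R$ has about $2^{\log\log H}$ squarefree divisors. The discriminants of the $q_i$ have about $n\log\log H$ prime factors in total, each of which imposes a sign condition on $d$. Once $n\geq2$, no divisor should survive.

Genus theory was used in a similar way by Bhargava--Poonen \cite{BP}, to obstruct integral points on the stack quotient of a single conic. Such comparisons of prime counts also govern Selmer groups, through Tamagawa ratios; see Koymans--Smith \cite{KS}. In bounding a Selmer group one can ignore the largest primes at the cost of a constant factor. We need a set to be empty and cannot do this, so we must control all divisors of $R$ up to $|R|^{1/2}$.

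\begin{rem}
Our theorems count coefficient tuples in this family, with this height. We make no claim about other orderings, nor that the exponents are optimal.
\end{rem}

\subsection{Outline}
In Section \ref{sec:descent} we define the varieties and their descent sets. Section \ref{sec:lattices} bounds how often a given integer divides $R$, in the full range that we need. Section \ref{sec:analytic} collects the input from sieves and Dirichlet characters. These are combined in Section \ref{sec:average} to show that the descent set is almost always empty. In Section \ref{sec:local} we treat local solubility and deduce the results above.

\subsection{Notation and Conventions}
The integer $n\geq2$ and the even integer $k\geq2$ are fixed, and we put $m=2^n$. Implied constants may depend on $n$, $k$ and $\varepsilon$, and $H$ is taken sufficiently large in terms of these. We abbreviate $\cL=\log H$.

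For a field $L$ we write $(a,b)_L\in\Br L$ for the class of the quaternion algebra, and $(a,b)_p\in\{\pm1\}$ is the Hilbert symbol over $\QQ_p$. The adeles of $\QQ$ are $\Ad$, and $\Br_1X$ is the algebraic Brauer group. Squarefree integers may have either sign. The number of primes dividing $d$ is $\omega(d)$, and $\cont(q)$ is the greatest common divisor of the coefficients of a form $q$.

\section{Descent Sets}\label{sec:descent}
This section reduces the existence of points of odd degree to a question about the divisors of one integer.

\subsection{The Varieties}
\begin{definition}\label{def:family}
A parameter is a tuple $t=(q,(F_I)_I)$ of the following kind.
\begin{itemize}
\item $q=(q_1,\dots,q_n)$, where $q_i=a_iu_i^2+b_iu_iv_i+c_iv_i^2$. We write $D_i=b_i^2-4a_ic_i$.
\item $I$ runs over the subsets of $\{1,\dots,n\}$ of even size. The form $F_I$ has degree $k-1$ in $x_i=(u_i,v_i)$ for $i\in I$, and degree $k$ in $x_i$ for $i\notin I$. We write $F=F_\emptyset$.
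\end{itemize}
Putting $z_I=\prod_{i\in I}z_i$, we define
\begin{equation}\label{eq:Y}
Y_t:\quad z_i^2=q_i(x_i)\quad(1\leq i\leq n),\qquad w^2=\Phi:=\sum_Iz_IF_I.
\end{equation}
Here $(x_i,z_i)\neq0$, and solutions are taken up to scaling $(x_i,z_i)$ by $\lambda_i$ and $w$ by $(\lambda_1\cdots\lambda_n)^{k/2}$. So $Y_t$ is a double cover of the product of the conics $C_i:z_i^2=q_i(x_i)$. Let $\iota$ be the involution which negates $w$ and every $z_i$, and put $X_t=Y_t/\iota$.
\end{definition}

Factor $q_i=\prod_{\pm}(\beta_i^\pm u_i-\alpha_i^\pm v_i)$ over an algebraic closure, and set
\[R=R(q,F)=\prod F\big((\alpha_1^\pm,\beta_1^\pm),\dots,(\alpha_n^\pm,\beta_n^\pm)\big),\]
where the product is over all $m$ choices of signs. This is the iterated resultant of $F$ with $q_1,\dots,q_n$. It is therefore an integer polynomial in the coefficients, homogeneous of degree $m$ in those of $F$ and of degree $km/2$ in those of each $q_i$. Over any field, $R$ vanishes if $q_1,\dots,q_n,F$ have a common geometric zero in $(\PP^1)^n$. The converse holds provided that no $q_i$ is the zero form.

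\begin{definition}
A parameter over a field of characteristic $0$ is \emph{regular} if $D_1\cdots D_nR\neq0$ and $\Phi=0$ defines a smooth divisor on $\prod_iC_i$. We write $\cF(H)$ for the set of regular integral parameters in the box
\begin{equation}\label{eq:box}
|q_i|\leq H,\qquad|F_I|\leq H^{(nk-|I|)/2}.
\end{equation}
We write $\cQ(H)$ for the set of integral $q$ with all $|q_i|\leq H$, and $B=H^{nk/2}$ for the bound on $|F|$.
\end{definition}

\begin{lemma}\label{lem:geometry}
The regular parameters form a nonempty Zariski open set. For regular $t$ the involution $\iota$ acts freely, and $X_t$ is smooth, projective and geometrically integral, with $H^j(X_t,\cO)=0$ for $0<j<n$. Its canonical bundle is ample if $k\geq4$, and trivial if $k=2$ and $n$ is odd. If $n=k=2$ then $X_t$ is an Enriques surface.
\end{lemma}
\begin{proof}
Regularity is an open condition. If all $D_i\neq0$ then the forms $F$ alone give a basepoint free linear system on $\prod_iC_i$, so regular parameters exist by Bertini's theorem.

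Let $t$ be regular. Then $Y_t$ is a double cover with smooth nonempty branch divisor, so it is smooth, projective and geometrically integral. At each of its points all $x_i$ are nonzero. A fixed point of $\iota$ would therefore have $w=z_1=\dots=z_n=0$, forcing $R=0$.

Geometrically $\prod_iC_i\cong(\PP^1)^n$, and the direct image of $\cO_{Y_t}$ is $\cO\oplus\cO(-k,\dots,-k)$. This gives the vanishing of cohomology. The canonical bundle of $Y_t$ is the pullback of $\cO(k-2,\dots,k-2)$, which is ample for $k\geq4$. For $k=2$ it is trivialised by
\[(z_1\cdots z_nw)^{-1}\bigwedge_i(u_i\,dv_i-v_i\,du_i),\]
on which $\iota$ acts by $(-1)^{n+1}$. The remaining claims follow.
\end{proof}

All sides of the box \eqref{eq:box} tend to infinity with $H$. Hence $\#\cF(H)$ is asymptotic to the total number of integral parameters in it.

\subsection{Local Theory}
Let $t$ be regular and integral, and let $L$ be a field of characteristic $0$. The twist of the $\mu_2$-torsor $Y_t\to X_t$ by $\eta\in L^\times$ is
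\begin{equation}\label{eq:twist}
Y_t^\eta:\quad z_i^2=\eta q_i(x_i),\qquad w^2=\eta\Big(F+\sum_{I\neq\emptyset}\eta^{-|I|/2}z_IF_I\Big).
\end{equation}
Up to isomorphism it depends only on $\eta$ modulo squares. Every point of $X_t(L)$ lifts to $Y_t^\eta(L)$ for some $\eta$.

\begin{lemma}\label{lem:ramified}
Let $L/\QQ_p$ be finite, and let $\eta\in L^\times$ have odd valuation. If $Y_t^\eta(L)\neq\emptyset$ then $p\mid R$.
\end{lemma}
\begin{proof}
Let $\nu$ be the normalised valuation. We may assume that $\nu(\eta)=1$, and scale a point so that every $x_i$ is integral and primitive. The first equations in \eqref{eq:twist} give $\nu(z_i)\geq1$ and then $\nu(q_i(x_i))\geq1$. Each term of the sum over $I\neq\emptyset$ now has valuation at least $|I|/2\geq1$. If $F(x)$ were a unit we would have $\nu(w^2)=1$, which is impossible. So $x$ reduces to a common zero of $q_1,\dots,q_n,F$.
\end{proof}

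\subsection{Global Theory}
\begin{definition}
An integral tuple $q$ is \emph{generic} if $D_1,\dots,D_n$ are nonzero and independent in $\QQ^\times/\QQ^{\times2}$. For generic $q$, a squarefree integer $d$ is \emph{admissible} if each of the conics $z_i^2=dq_i(x_i)$ has a rational point. When $R\neq0$, the \emph{descent set} is
\[\cS(q,F)=\{d\textnormal{ admissible}:d\mid R(q,F)\}.\]
\end{definition}

Let $q$ be generic. Then $a_i\neq0$, and $4a_iq_i=(2a_iu_i+b_iv_i)^2-D_iv_i^2$. So the conic $z_i^2=\eta q_i(x_i)$ has an $L$-point if and only if $(D_i,a_i\eta)_L=0$. Let $\theta_i$ be a root of $q_i(u,1)$ and put $K=\QQ(\theta_1,\dots,\theta_n)$, a field of degree $m$. Writing $F(\theta)$ for the value of $F$ at $x_i=(\theta_i,1)$, we have
\begin{equation}\label{eq:norm}
R=(a_1\cdots a_n)^{km/2}N_{K/\QQ}F(\theta).
\end{equation}

\begin{proposition}\label{prop:descent}
Let $t$ be regular and integral, with $q$ generic. If $X_t$ has a closed point of odd degree, or if $X_t(\Ad)^{\Br_1}\neq\emptyset$, then $\cS(q,F)\neq\emptyset$.
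\end{proposition}
\begin{proof}
Suppose that $X_t(L)\neq\emptyset$ with $[L:\QQ]$ odd. Choose $\eta\in L^\times$ with $Y_t^\eta(L)\neq\emptyset$, and let $d$ be the squarefree integer in the square class of $N_{L/\QQ}\eta$. Corestricting the relation $(D_i,a_i\eta)_L=0$ gives $(D_i,a_i^{[L:\QQ]}d)_\QQ=0$. As the degree is odd, $d$ is admissible. If $p\mid d$ then $\eta$ has odd valuation at some place above $p$, and so $p\mid R$ by Lemma \ref{lem:ramified}. Thus $d\in\cS(q,F)$.

Suppose instead that $X_t(\Ad)^{\Br_1}\neq\emptyset$. By the descent theory of Colliot-Th\'el\`ene--Sansuc \cite[Theorem 6.1.2]{Sko}, an adelic point orthogonal to $\Br_1X_t$ lifts to an adelic point of $Y_t^d$ for some squarefree $d$. Then $d$ is admissible by the Hasse principle for conics, and $d\mid R$ by Lemma \ref{lem:ramified}.
\end{proof}

For $q\in\cQ(H)$ and $|F|\leq B$ we have $|R|\ll B^mH^{nkm/2}=B^{2m}$. Fix a constant $C_0=C_0(n,k)$ such that $|R|^{1/2}\leq C_0B^m$.

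\begin{lemma}\label{lem:complement}
Let $q\in\cQ(H)$ be generic, $|F|\leq B$ and $R\neq0$. If $\cS(q,F)$ is nonempty then it has an element with $|d|\leq C_0B^m$.
\end{lemma}
\begin{proof}
Since $km/2$ is even, \eqref{eq:norm} shows that $R$ is a norm from each $\QQ(\sqrt{D_i})$. That is, $(D_i,R)_\QQ=0$. So if $d\in\cS(q,F)$, the squarefree part $d'$ of $R/d$ is also in $\cS(q,F)$. Finally, $|dd'|\leq|R|$.
\end{proof}

\section{Divisors of the Resultant via Lattices}\label{sec:lattices}
We now fix a generic $q\in\cQ(H)$ and vary $F$ in the lattice $V\cong\ZZ^N$ of integral forms of degree $k$ in each $x_i$, where $N=(k+1)^n$. The moduli in Lemma \ref{lem:complement} are far larger than the side length $B$. Even so, the expected upper bound holds for each of them.

\begin{lemma}\label{lem:lattice}
Let $e\leq C_0B^m$ be positive and squarefree. For each $p\mid e$ let $\xi_p\in\PP^1(\FF_p)^n$ be a common zero of $q_1,\dots,q_n$, and put
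\[\Lambda=\{F\in V:F(\xi_p)=0\textnormal{ in }\FF_p\textnormal{ for all }p\mid e\}.\]
Then $\#\{F\in\Lambda:|F|\leq B\}\ll B^N/e$.
\end{lemma}
\begin{proof}
The lattice $\Lambda$ has index $e$ in $V$. A vector of the dual lattice has the form $\mu/e$, where $\mu:V\to\ZZ$ is linear and, for each $p\mid e$, is congruent modulo $p$ to a multiple of evaluation at $\xi_p$. Let $|\mu|$ be the largest absolute value of $\mu$ on a monomial. We claim that
\begin{equation}\label{eq:dual}
|\mu|\gg e/B\qquad\textnormal{whenever }\mu\neq0.
\end{equation}

Suppose first that $\mu(q_iM)\neq0$ for some $i$ and some monomial $M$ with $q_iM\in V$. This integer is divisible by $e$. Hence $e\leq3H|\mu|$, and \eqref{eq:dual} follows since $H\leq B$.

Otherwise $\mu$ vanishes on all multiples of the $q_i$. The space of rational binary forms of degree $k$, modulo multiples of $q_i$, maps isomorphically to $\QQ(\theta_i)$ under evaluation at $(\theta_i,1)$. Since $\bigotimes_i\QQ(\theta_i)=K$, the map $\mu$ factors through $F\mapsto F(\theta)$. Therefore
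\[\mu(F)=\Tr_{K/\QQ}(\gamma F(\theta))\qquad\textnormal{for some }\gamma\in K^\times.\]
For $J\subseteq\{1,\dots,n\}$ put $\ell_J=\prod_{i\in J}u_i\prod_{i\notin J}v_i$, and consider the integral $m\times m$ matrix
\[A=\Big(\mu\big(\ell_J\ell_{J'}(v_1\cdots v_n)^{k-2}\big)\Big)_{J,J'}.\]
It is the Gram matrix of the nondegenerate form $(\alpha,\beta)\mapsto\Tr(\gamma\alpha\beta)$ in the basis $(\ell_J(\theta))_J$ of $K$, so $\det A\neq0$. Modulo $p\mid e$ it is a scalar multiple of $(\ell_J(\xi_p)\ell_{J'}(\xi_p))_{J,J'}$, and so has rank at most $1$. Thus $e^{m-1}\mid\det A$, and $e^{m-1}\leq m!\,|\mu|^m$. It follows that $|\mu|\gg e\cdot e^{-1/m}\gg e/B$, which proves \eqref{eq:dual}.

By \eqref{eq:dual} and Mahler's transference theorem \cite[Chapter VIII]{Cas}, the successive minima $\lambda_1,\dots,\lambda_N$ of $\Lambda$ are all $O(B)$. The number of points to be counted is then
\[\ll\prod_{j}(1+B/\lambda_j)\ll\frac{B^N}{\lambda_1\cdots\lambda_N}\ll\frac{B^N}{e},\]
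using Minkowski's second theorem.
\end{proof}

\begin{notation}\label{not:weights}
For generic $q$ put $\Delta=2D_1\cdots D_n$ and $g=\prod_i\cont(q_i)$. For a prime $p\nmid g$, let $\rho(p)$ be the number of common zeros of $q_1,\dots,q_n$ in $\PP^1(\FF_p)^n$. Then $\rho(p)\leq m$, and for $p\nmid\Delta$ we have
\begin{equation}\label{eq:rho}
\rho(p)=\prod_{i=1}^n\Big(1+\Big(\frac{D_i}{p}\Big)\Big)=\sum_{J\subseteq\{1,\dots,n\}}\Big(\frac{D_J}{p}\Big),\qquad D_J=\prod_{i\in J}D_i.
\end{equation}
Define
\[h_q(d)=\prod_{p\mid d,\ p\nmid g}\frac{\rho(p)}{p},\qquad W(q)=\sum_{\substack{d\textnormal{ admissible}\\|d|\leq C_0B^m}}h_q(d).\]
\end{notation}

\begin{proposition}\label{prop:fixed q}
Let $q\in\cQ(H)$ be generic. Among the $F\in V$ with $|F|\leq B$, the proportion with $R\neq0$ and $\cS(q,F)\neq\emptyset$ is $O(\min\{1,W(q)\})$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:complement}, it suffices to show that an admissible $d$ with $|d|\leq C_0B^m$ divides $R$ for a proportion $O(h_q(d))$ of the $F$. Let $e$ be the product of the primes which divide $d$ but not $g$, and let $p\mid e$.

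A rational point on $z_i^2=dq_i(x_i)$, scaled so that $x_i$ is primitive, has $p\mid q_i(x_i)$. So the nonzero form $q_i\bmod p$ has a zero in $\PP^1(\FF_p)$, and hence all of its zeros lie there. Consequently, if $p\mid R$ then $F$ vanishes at one of the $\rho(p)$ common zeros. The forms with $d\mid R$ thus lie in a union of $\prod_{p\mid e}\rho(p)$ lattices, to each of which Lemma \ref{lem:lattice} applies.
\end{proof}

\section{Recalling Analytic Tools}\label{sec:analytic}
Here we put some standard estimates into the form in which we will apply them.

\subsection{Sieve Bounds}
\begin{lemma}\label{lem:sieve}
Fix $s\geq1$ and $A\geq1$. For each prime $p$ let $\Omega_p\subseteq(\ZZ/p^2\ZZ)^s$ have density $\beta_p\leq A/p$. For $y\in\ZZ^s$ let $\nu(y)$ be the number of $p\leq H$ with $y\bmod p^2\in\Omega_p$. Then for $0\leq\tau\leq1$, with the convention $0^0=1$, the mean of $\tau^{\nu(y)}$ over $|y|\leq H$ is
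\[\ll_{s,A}\exp\Big(-(1-\tau)\sum_{p\leq H}\beta_p\Big).\]
\end{lemma}
\begin{proof}
We may discard the primes outside $(2A,H^{1/10}]$. This can only increase the mean, and it changes the bound by a constant factor. For squarefree $r\leq H^{1/5}$, the proportion of $y$ lying in $\Omega_p$ for all $p\mid r$ is $(1+O(r^2/H))\prod_{p\mid r}\beta_p$. By Selberg's sieve \cite[Chapter 6]{IK}, for any set $\mathcal P$ of the remaining primes, the proportion of $y$ avoiding $\Omega_p$ for all $p\in\mathcal P$ is $\ll_{s,A}\prod_{p\in\mathcal P}(1-\beta_p)$.

Now choose $\mathcal P$ at random, including each prime independently with probability $1-\tau$. Taking expectations shows that the mean of $\tau^{\nu(y)}$ is $\ll\prod_p(1-(1-\tau)\beta_p)$.
\end{proof}

The first application is Serre's bound for soluble conics \cite{Ser90}, made uniform in a twist.

\begin{lemma}\label{lem:serre}
Let $d$ be a nonzero integer with $\log|d|\ll\cL$. Among the binary quadratic forms $q_0$ with $|q_0|\leq H$, the proportion for which $z^2=dq_0(x)$ is a smooth conic with a rational point is $O(\cL^{-1/2+\varepsilon})$.
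\end{lemma}
\begin{proof}
Write $q_0=(a,b,c)$ and $D=b^2-4ac$. For $p\nmid2d$ let $\Omega_p$ be defined by $(\frac{ad}{p})=-1$ and $p\,\|\,D$, and for other $p$ let it be empty. If $q_0\in\Omega_p$ then $(D,ad)_p=-1$, so the conic has no point. When $p\nmid2a$, the value $D\bmod p^2$ is equidistributed as $c$ varies. Hence $\beta_p=(p-1)^2/(2p^3)$ for $p\nmid2d$. Since $\sum_{p\mid2d}1/p\leq\log\log\cL+O(1)$, the claim follows from Lemma \ref{lem:sieve} with $\tau=0$.
\end{proof}

\begin{lemma}\label{lem:P}
For generic $q$, let $P(q)$ be the set of odd primes with $p\,\|\,D_1\cdots D_n$. For $0<\tau\leq1$,
\[\frac1{\#\cQ(H)}\sum_{q\in\cQ(H)\textnormal{ generic}}\tau^{\#P(q)}\ll\cL^{-n(1-\tau)}.\]
\end{lemma}
\begin{proof}
Each of the conditions $p\mid D_i$ and $p\,\|\,D_i$ has density $1/p+O(p^{-2})$. So $p\,\|\,D_1\cdots D_n$ has density $n/p+O(p^{-2})$, and Lemma \ref{lem:sieve} applies.
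\end{proof}

\subsection{Exceptional Characters}
For the rest of the article fix a small $\varepsilon>0$, and put
\[Z=\exp(\cL^\varepsilon),\qquad\sigma=1+1/\cL.\]

\begin{definition}
A nontrivial primitive real Dirichlet character $\chi$ of conductor at most $H^{3n}$ is \emph{exceptional} if
\[\Big|\sum_{p>Z}\chi(p)p^{-\sigma}\Big|>\cL^{-n}.\]
\end{definition}

Such characters are rare, by the zero density argument familiar from the study of $L(1,\chi)$ (see e.g.\ \cite{GS}).

\begin{lemma}\label{lem:exceptional}
Every exceptional character has conductor greater than $\cL^{8n^2}$. The number with conductor at most $T$ is $O(T^{1/(8n)})$.
\end{lemma}
\begin{proof}
The primes $p>\exp(\cL^2)$ contribute $O(\cL\exp(-\cL))$ to the sum. So, by partial summation, $\chi$ is not exceptional provided that its twisted Chebyshev function satisfies
\begin{equation}\label{eq:psi}
\psi(y,\chi)\ll y\cL^{-n-1}\qquad\textnormal{for }Z\leq y\leq\exp(\cL^2).
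\end{equation}
For conductors at most $\cL^{8n^2}\leq(\log y)^{8n^2/\varepsilon}$, this follows from the Siegel--Walfisz theorem.

Now put $\kappa=1/(80n)$ and $T_0=\cL^{n+5}$. Suppose that $L(s,\chi)$ has no zero with $\Re s\geq1-\kappa$ and $|\Im s|\leq T_0$. The explicit formula \cite[Proposition 5.25]{IK}, truncated at height $T_0$, then gives
\[\psi(y,\chi)\ll y^{1-\kappa}\cL^{O(1)}+y\cL^4/T_0\]
in the range of \eqref{eq:psi}, and so \eqref{eq:psi} holds. By the zero density theorem \cite[Theorem 12.2]{Mon}, the number of primitive characters of conductor at most $T$ which do have such a zero is $\ll(T^2T_0)^{3\kappa}(\log TT_0)^{14}$. For $T\geq\cL^{8n^2}\geq T_0$ this is $O(T^{10\kappa})$, as required.
\end{proof}

\section{Descent Sets on Average}\label{sec:average}
It remains to average the bound of Proposition \ref{prop:fixed q} over $q$. We state the outcome first. Put
\[\delta_n=\max_{0\leq\lambda\leq1}\big(n(1-2^{-\lambda})-\lambda\big).\]
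For $n=2$ the maximum is at $2^\lambda=2\log2$, giving $\delta_2=1-\frac{1+\log\log2}{\log2}$. For $n\geq3$ it is at $\lambda=1$, giving $\delta_n=\frac n2-1$.

\begin{theorem}\label{thm:empty}
Among the pairs $(q,F)$ with $q\in\cQ(H)$ and $|F|\leq B$, all but a proportion $\ll\cL^{-\delta_n+O(\varepsilon)}$ have $q$ generic, $R\neq0$ and $\cS(q,F)=\emptyset$.
\end{theorem}

\subsection{Good Tuples}
\begin{definition}
A tuple $q\in\cQ(H)$ is \emph{good} if
\begin{enumerate}
\item $q$ is generic;
\item $\cont(q_i)\leq\cL^n$ for every $i$;
\item no exceptional character has conductor dividing $8D_1\cdots D_n$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
All but a proportion $O(\cL^{-n})$ of the $q\in\cQ(H)$ are good.
\end{lemma}
\begin{proof}
For nonempty $J$, the polynomial $D_J$ is not a square over $\overline\QQ$. The tuples failing (1) therefore lie in a thin set, and have proportion $O(H^{-1/2}\log H)$ by \cite[\S13.1]{SerMW}. Generic tuples failing (2) have proportion $\ll\sum_{r>\cL^n}r^{-3}\ll\cL^{-2n}$.

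For (3), let $r\leq5H^2$ be positive and squarefree. Given $a_i$ and $c_i$, the condition $r\mid D_i$ allows at most $2^{\omega(r)}$ classes of $b_i$ modulo $r$. So it holds with proportion
\[\ll2^{\omega(r)}(r^{-1}+H^{-1})\ll r^{-1/3}.\]
Let $f$ be the conductor of a primitive real character. Its odd part $f'$ is squarefree, and $f'\geq f/8$. If $q$ is generic and $f\mid8D_1\cdots D_n$, then $r=\gcd(f',D_i)$ satisfies $(f')^{1/n}\leq r\leq5H^2$ for some $i$. Summing over $i$ and $r\mid f'$, this happens with proportion $O(f^{-1/(4n)})$. By Lemma \ref{lem:exceptional} and a dyadic decomposition, the sum of these bounds over all exceptional characters is $\ll(\cL^{8n^2})^{-1/(8n)}=\cL^{-n}$.
\end{proof}

Write $W(q)=W_1(q)+W_2(q)$, where $W_1(q)$ is the contribution of those $d$ with no prime factor greater than $Z$.

\subsection{The Smooth Contribution}
For these $d$ the saving comes from varying $q$.

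\begin{lemma}\label{lem:W1}
We have
\[\frac1{\#\cQ(H)}\sum_{q\textnormal{ good}}W_1(q)\ll\cL^{-n/2+O(\varepsilon)}.\]
\end{lemma}
\begin{proof}
Fix a squarefree $d$ with $|d|\leq C_0B^m$. Directly from the definition,
\[h_q(d)\leq\frac{m^{\omega(d)}}{|d|}\prod_i\cont(q_i).\]
A form of content $r\leq\cL^n$ is $r$ times a form with coefficients at most $H/r$. Applying Lemma \ref{lem:serre} with $H/r$ and $dr$, the forms $q_i$ of content $r$ for which $z^2=dq_i$ is smooth and soluble have proportion $O(r^{-3}\cL^{-1/2+\varepsilon})$. We weight this by $r$, sum over $r$, and multiply over $i$, to obtain
\[\frac1{\#\cQ(H)}\sum_{\substack{q\textnormal{ good}\\d\textnormal{ admissible for }q}}h_q(d)\ll\frac{m^{\omega(d)}}{|d|}\cL^{-n/2+n\varepsilon}.\]
The sum of $m^{\omega(d)}/|d|$ over the relevant $d$ is at most $2\prod_{p\leq Z}(1+m/p)\ll\cL^{m\varepsilon}$.
\end{proof}

\subsection{The Contribution of Large Primes}
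For the other $d$ we obtain a saving for each good $q$ separately.

\begin{lemma}\label{lem:W2}
If $q$ is good then
\[W_2(q)\ll\cL^{O(\varepsilon)}\big(2^{-\#P(q)}\cL+\cL^{-n}\big).\]
\end{lemma}
\begin{proof}
Write $P=P(q)$. Factor $d=d_1f$, where $f>0$ is the product of the primes $p\mid d$ with $p>Z$ and $p\nmid\Delta$. Then $h_q(d)=h_q(d_1)h_q(f)$.

We first sum over $d_1$. Since $g\leq\cL^{n^2}<Z$, we have $2^{\omega(g)}\ll\cL^\varepsilon$. Also $\omega(\Delta)\ll\cL$. Hence
\begin{equation}\label{eq:d1}
\sum_{d_1}h_q(d_1)\leq2\cdot2^{\omega(g)}\prod_{p\leq Z\textnormal{ or }p\mid\Delta}\Big(1+\frac mp\Big)\ll\cL^{O(\varepsilon)}.
\end{equation}
If $d$ contributes to $W_2(q)$ and $f=1$, then $d_1$ is divisible by a prime $p>Z$ which divides $\Delta$ but not $g$. By \eqref{eq:d1}, such $d$ contribute $O(\cL^{1+O(\varepsilon)}/Z)$, which is negligible.

Now fix $d_1$, and let $\Sigma$ be the sum of $h_q(f)$ over those $1<f\leq C_0B^m$ for which $d_1f$ is admissible. By \eqref{eq:d1}, it is enough to show that
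\begin{equation}\label{eq:Sigma}
\Sigma\ll2^{-\#P}\cL+\cL^{-n}.
\end{equation}
For $\ell\in P$ there is an $i$ with $\ell\,\|\,D_i$. Since $\ell\nmid f$, admissibility gives
\[1=(D_i,a_id_1f)_\ell=(D_i,a_id_1)_\ell\Big(\frac f\ell\Big).\]
So $(\frac f\ell)$ equals a sign $\epsilon_\ell$ which does not depend on $f$. We detect these conditions with the nonnegative factor $\prod_{\ell\in P}\frac12(1+\epsilon_\ell(\frac f\ell))$. We then use $f^{-1}\ll f^{-\sigma}$, valid since $f\leq H^{O(1)}$, and drop the upper bound on $f$. Expanding the product over $\ell$ gives
\begin{equation}\label{eq:expand}
\Sigma\ll2^{-\#P}\sum_r|E_r-1|,\qquad E_r=\prod_{p>Z,\ p\nmid\Delta}\Big(1+\Big(\frac pr\Big)\frac{\rho(p)}{p^\sigma}\Big),
\end{equation}
where $r$ runs over the $2^{\#P}$ positive divisors of $\prod_{\ell\in P}\ell$.

On primes $p\nmid\Delta$, the symbol $(\frac{D_J}p)(\frac pr)$ agrees with a primitive real character $\chi_{J,r}$. Its conductor divides $8D_1\cdots D_n$, and so is at most $H^{3n}$. By \eqref{eq:rho},
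\[\log E_r=\sum_J\sum_{p>Z}\chi_{J,r}(p)p^{-\sigma}+O(\cL/Z).\]
As $q$ is good, each nontrivial $\chi_{J,r}$ contributes at most $\cL^{-n}$ in absolute value. A trivial one contributes at most $\log\cL+O(1)$.

The character $\chi_{J,r}$ is trivial exactly when $(-1)^{(r-1)/2}rD_J$ is a square. For each $J$ this happens for at most one $r$. Since $q$ is generic, for each $r$ it happens for at most one $J$. So there are at most $m$ values of $r$ for which a trivial character occurs, and for these $E_r\ll\cL$. For all other $r$ we have $E_r-1\ll\cL^{-n}$. Substituting in \eqref{eq:expand} proves \eqref{eq:Sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:empty}]
The pairs with $R=0$ lie on a hypersurface, and have proportion $O(1/H)$. By Lemma \ref{lem:good} we may assume that $q$ is good. By Proposition \ref{prop:fixed q}, it then suffices to bound the average of $\min\{1,W(q)\}$.

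For $y\geq0$ and $0\leq\lambda\leq1$ we have $\min\{1,y\}\leq y^\lambda$. Hence Lemma \ref{lem:W2} gives
\[\min\{1,W(q)\}\ll W_1(q)+\cL^{\lambda+O(\varepsilon)}2^{-\lambda\#P(q)}+\cL^{-n+O(\varepsilon)}.\]
By Lemma \ref{lem:W1}, and Lemma \ref{lem:P} with $\tau=2^{-\lambda}$, the average of the right hand side is
\[\ll\cL^{O(\varepsilon)}\big(\cL^{-n/2}+\cL^{\lambda-n(1-2^{-\lambda})}\big).\]
Choosing the optimal $\lambda$, and noting that $\delta_n<n/2$, completes the proof.
\end{proof}

\section{Local Solubility}\label{sec:local}
We finally show that local obstructions do not account for Theorem \ref{thm:empty}. We follow the method of Poonen--Voloch \cite{PV} and Bright--Browning--Loughran \cite{BBL}. As the sides of our box are unequal, we use Ekedahl's sieve in the following form.

\begin{lemma}[{\cite[Lemma 5.1]{Poo}}]\label{lem:ekedahl}
Let $f_1,f_2\in\ZZ[t_1,\dots,t_M]$ be coprime over $\QQ$. Consider the integral $t$ for which some prime $p>y$ divides both $f_1(t)$ and $f_2(t)$. Their upper density in the boxes $0<t_j\leq B_j$, as $\min_jB_j\to\infty$, tends to $0$ as $y\to\infty$.
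\end{lemma}

\subsection{Integrality in Codimension One}
Let $\Aff^M$ be the space of parameters over $\ZZ[1/2]$. Define an affine scheme $U'\to\Aff^M$ by the equations \eqref{eq:Y}, with all $v_i=1$ and with $z_1\cdots z_nw$ inverted. It is \'etale over $\Aff^M\times\Aff^n$, and $\iota$ acts freely on it. So $U=U'/\iota$ is smooth over $\Aff^M$. For regular $t$, the fibre $U_t$ is open in $X_t$.

\begin{lemma}\label{lem:codim}
The set $E\subseteq\Aff^M$ over which the fibre of $U$ is not geometrically integral is constructible. Its intersection with $\Aff^M_\QQ$ has codimension at least $2$.
\end{lemma}
\begin{proof}
Constructibility is \cite[9.7.7]{EGA}. For the codimension we work over $\overline\QQ$, and fix $q$.

Suppose that all $D_i\neq0$. Then $U'_t$, and hence $U_t$, is integral unless $\Phi$ is the square of a section of $\cO(k,\dots,k)$ on $\prod_iC_i\cong(\PP^1)^n$. These squares form a set of dimension $(k+1)^n$, which is the number of coefficients of $F$. The linear map $(F_I)_I\mapsto\Phi$ is injective, and the $F_I$ with $I\neq\emptyset$ have at least $4$ further coefficients. So $E$ has codimension at least $4$ above such $q$.

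It remains to see that $E$ is not dense in any of the irreducible divisors $D_i=0$. By symmetry take $i=1$. A general point of this divisor has $q_1=\ell^2$ for a nonzero linear form $\ell$, and $D_2\cdots D_n\neq0$. Then $U'_t$ is the disjoint union of the two pieces $z_1=\pm\ell$, which $\iota$ exchanges. Thus $U_t$ is isomorphic to the piece $z_1=\ell$. This is integral unless the restriction of $\Phi$ to $\PP^1\times C_2\times\dots\times C_n$ is a square. Being a square is a closed condition on $(F_I)_I$. By Bertini's theorem it fails when $F$ is general and the other $F_I$ vanish, and so it fails generically.
\end{proof}

\begin{proposition}\label{prop:ELS}
We have
\[\liminf_{H\to\infty}\frac{\#\{t\in\cF(H):X_t(\Ad)\neq\emptyset\}}{\#\cF(H)}>0.\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:codim}, there are integer polynomials $f_1,f_2$, coprime over $\QQ$, which vanish on $E$ in every characteristic $p>p_0$, for some $p_0\geq2$. We enlarge $p_0$ so that two further statements hold for $p>p_0$. First, by the Lang--Weil estimate, every geometrically integral fibre of $U$ over $\Aff^M(\FF_p)$ has an $\FF_p$-point. Second, the density $\gamma_p=O(p^{-2})$ of $\{f_1=f_2=0\}$ in $\FF_p^M$ is at most $1/2$. By Hensel's lemma, $U_t(\QQ_p)\neq\emptyset$ whenever $p>p_0$ does not divide both $f_1(t)$ and $f_2(t)$.

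At the other places we use the point $x_i=(0,1)$. Put $Q=8\prod_{p\leq p_0}p$. Require that, modulo $Q$, all $c_i\equiv1$, that $F(x)\equiv1$, and that $F_I(x)\equiv0$ for $I\neq\emptyset$. For $p\leq p_0$ we may then take $z_i=\sqrt{c_i}\in\ZZ_p$, and $\Phi\equiv1\bmod Q$ is a square in $\ZZ_p$. Require also that every coefficient of $t$ is positive. Then taking $z_i=\sqrt{c_i}>0$ gives $\Phi>0$, and so a real point.

These conditions hold for a proportion $c>0$ of the box \eqref{eq:box}, as $H\to\infty$. Imposing also the conditions at the primes $p_0<p\leq y$ leaves a proportion at least $c\prod_{p>p_0}(1-\gamma_p)>0$, whatever the value of $y$. By Lemma \ref{lem:ekedahl}, for large $y$ the primes $p>y$ remove less than half of this. The parameters which are not regular have density $0$, so the result follows.
\end{proof}

\subsection{Proofs of Main Theorems}
The statements in the introduction are contained in the following two results.

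\begin{theorem}[Theorems \ref{thm:INTRO enriques} and \ref{thm:INTRO general}]\label{thm:main}
Let $n\geq2$, let $k\geq2$ be even, and let $\varepsilon>0$. For all but a proportion $O((\log H)^{-\delta_n+\varepsilon})$ of the $t\in\cF(H)$, the variety $X_t$ has no closed point of odd degree and $X_t(\Ad)^{\Br_1}=\emptyset$. The set of $t$ with $X_t(\Ad)\neq\emptyset$ has positive lower density.
\end{theorem}
\begin{proof}
The box \eqref{eq:box} is a product, and the descent set depends only on $(q,F)$. Since $\cF(H)$ has density $1$ in the box, the first claim follows from Theorem \ref{thm:empty} and Proposition \ref{prop:descent}, after rescaling $\varepsilon$. The second is Proposition \ref{prop:ELS}.
\end{proof}

\begin{corollary}[Corollary \ref{cor:INTRO}]\label{cor:main}
Let $n\geq2$ and let $k\geq2$ be even. Among the $t\in\cF(H)$ with $X_t(\Ad)\neq\emptyset$, consider those for which $X_t$ has no zero-cycle of odd degree and $X_t(\Ad)^{\Br_1}=\emptyset$. Their proportion tends to $1$ as $H\to\infty$.
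\end{corollary}
\begin{proof}
A zero-cycle of odd degree has a closed point of odd degree in its support. As $\delta_n>0$, Theorem \ref{thm:main} shows that there are $o(\#\cF(H))$ exceptions among $\gg\#\cF(H)$ locally soluble members.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBMPV} F. Balestrieri, J. Berg, M. Manes, J. Park and B. Viray, \emph{Insufficiency of the Brauer--Manin obstruction for Enriques surfaces}, arXiv:1501.04974.
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{Bha} M. Bhargava, \emph{Most hyperelliptic curves over $\QQ$ have no rational points}, arXiv:1308.0395.
\bibitem{BGW} M. Bhargava, B. H. Gross and X. Wang, \emph{A positive proportion of locally soluble hyperelliptic curves over $\QQ$ have no point over any odd degree extension}, J. Amer. Math. Soc. \textbf{30} (2017).
\bibitem{BP} M. Bhargava and B. Poonen, \emph{The local-global principle for integral points on stacky curves}, J. Algebraic Geom. \textbf{31} (2022).
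\bibitem{Bri} M. Bright, \emph{Obstructions to the Hasse principle in families}, arXiv:1607.01303.
\bibitem{BBL} M. Bright, T. D. Browning and D. Loughran, \emph{Failures of weak approximation in families}, Compos. Math. \textbf{152} (2016).
\bibitem{BLS} T. D. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. \textbf{197} (2023).
\bibitem{BZ} T. D. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.
\bibitem{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem{GS} A. Granville and K. Soundararajan, \emph{The distribution of values of $L(1,\chi_d)$}, Geom. Funct. Anal. \textbf{13} (2003).
\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).
\bibitem{Hor} E. Horikawa, \emph{On the periods of Enriques surfaces. I}, Math. Ann. \textbf{234} (1978).
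\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{KS} P. Koymans and A. Smith, \emph{Tamagawa ratios and unbounded Selmer moments}, arXiv:2606.31649.
\bibitem{Mon} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. \textbf{227}, Springer, 1971.
\bibitem{Poo} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. \textbf{118} (2003).
\bibitem{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004.
\bibitem{Ser90} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\Br_2(\QQ(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990).
\bibitem{SerMW} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.
\bibitem{Sko} A. N. Skorobogatov, \emph{Torsors and rational points}, Cambridge Univ. Press, 2001.
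\bibitem{VAV} A. V\'arilly-Alvarado and B. Viray, \emph{Failure of the Hasse principle for Enriques surfaces}, Adv. Math. \textbf{226} (2011).
\end{thebibliography}

\end{document}
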